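\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}\def\bR{\mathbb R}
\def\bF{\mathbb F}\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\bb{\mathbf b}\def\bc{\mathbf c}\def\be{\mathbf e}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}\def\bw{\mathbf w}
\def\one{\mathbf 1}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cX{\mathcal X}
\def\fS{\mathfrak S}\def\fJ{\mathfrak J}
\def\loc{\mathrm{loc}}
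\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The Waring--Goldbach problem for random forms]{The Waring--Goldbach problem for random forms in polynomially many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral form of degree $d$ in $s>\binom{d+3}{4}$ variables. We show that, for all $F$ outside a set of upper density $O(e^{-cs})$, every integer with the parity of $F(1,\dots,1)$ is the value of $F$ at infinitely many points with prime coordinates. For infinitely many prime zeros, $s>\binom{d+1}{2}$ suffices. For forms of no special shape, such conclusions have previously required exponentially many variables. The main step is a local-global principle for the representation of a fixed form by almost all forms. It includes the Hasse principle for lines on almost all hypersurfaces of degree $d\ge5$, throughout the range in which the variety of lines is Fano.
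\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$ and let $V$ be the lattice of forms of degree $d$ in $x_1,\dots,x_s$ with integer coefficients. Listing the coefficients identifies $V$ with $\bZ^N$, where $N=\binom{d+s-1}{d}$. We write $\|F\|$ for the Euclidean norm and put
\[V[A]=\{F\in V:\|F\|\le A\}.\]
The density of a set $S\subset V$ is the limit of $\#(S\cap V[A])/\#V[A]$ as $A\to\infty$, and its upper density is the upper limit. A statement holds for almost all $F$ if it fails on a set of density zero. For $n\in\bZ$, let
\[\pi_F(n;P)=\#\{(p_1,\dots,p_s):p_i\le P\text{ odd primes},\ F(p_1,\dots,p_s)=n\}.\]
This vanishes unless $n\equiv F(\one)\pmod 2$, where $\one=(1,\dots,1)$.

Browning, Le Boudec and Sawin \cite{BLS} proved the conjecture of Poonen and Voloch \cite{PV} that almost all forms in $s>d$ variables satisfy the Hasse principle, except for cubic surfaces, which have since been treated by Browning and Zanoli \cite{BZ}. Holdridge \cite{Hol} proved the analogue for primes: if $s>d$ and $(d,s)\ne(2,3),(3,4)$, then almost every form with a zero in $(\bR^+)^s$ and in each $(\bZ_p^\times)^s$ has a zero with prime coordinates.

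These works count solutions whose size is bounded in terms of $\|F\|$. For any one form, the count therefore concerns one equation and finitely many solutions. It does not tell us whether there are infinitely many prime solutions, or which integers are represented. For forms of no special shape, the known answers to these questions need a number of variables exponential in $d$. Our main result answers both, for most forms, with a number polynomial in $d$.

\begin{thm}\label{main}
Suppose that $d\ge2$ and $s>\binom{d+3}{4}$. There is a set $\cE\subset V$ of upper density $O(e^{-cs})$ such that, for every $F\in V\setminus\cE$ and every integer $n\equiv F(\one)\pmod2$, we have
\begin{equation}\label{lower}
\pi_F(n;P)\gg_{F,n}\frac{P^2}{(\log P)^s}\qquad\text{for all sufficiently large $P$.}
\end{equation}
Here $c>0$ and the constant implied in $O(e^{-cs})$ are absolute.
\end{thm}

The bound for the exceptional set is best possible, apart from the value of $c$. The forms whose first partial derivatives at $\one$ are all even have density at least $2^{-s}$, and they satisfy $F(\bx)\equiv F(\one)\pmod4$ whenever all the $x_i$ are odd.

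Fewer variables are needed for a single equation, or for integer solutions.

\begin{thm}\label{fewer}
Let $d\ge2$. Each of the following holds for all $F$ outside a set of upper density $O(e^{-cs})$, with absolute constants.
\begin{enumerate}[(i)]
\item If $s>\binom{d+1}{2}$ and $F(\one)$ is even, then \eqref{lower} holds for $n=0$.
\item If $s>\binom{d+1}{2}$, then $F(\bZ^s)=\bZ$. In particular, $F$ takes infinitely many prime values.
\item If $s>\binom{d+2}{3}$, the integer $n$ is fixed in advance, and $F(\one)\equiv n\pmod2$, then \eqref{lower} holds.
\end{enumerate}
\end{thm}

The zeros in (i) lie on a projective line. For zeros of this kind there is an exact local-global principle.

\begin{thm}\label{lines}
Suppose that $d\ge5$ and $s>\binom{d+1}{2}$. For almost all $F\in V$, the following are equivalent.
\begin{enumerate}[(a)]
\item $F$ vanishes on a two-dimensional subspace of $\bQ^s$ in which the points with prime coordinates are Zariski dense.
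\item $F$ vanishes on a two-dimensional subspace of $\bR^s$ that meets $(\bR^+)^s$ and, for each prime $p$, on a two-dimensional subspace of $\bQ_p^s$ that meets $(\bZ_p^\times)^s$.
\end{enumerate}
The forms with these properties have positive density.
\end{thm}

Let us compare these statements with what is known for individual forms. Cook and Magyar \cite{CM} obtained the first general local-global principle in the primes, with a bound of tower type in $d$. Yamagishi \cite{Yam} and Liu and Zhao \cite{LZ} reduced this to $4^d$ times a polynomial in $d$, and Diao and Yamagishi \cite{DY} have recently treated $F=0$ for nonsingular $F$ with $d\ge4$ and $s\ge24d^42^d$. Even for integer solutions, Birch \cite{Bir} requires $s>(d-1)2^d$, and refinements such as \cite{BP,DW} remain exponential. The same is true of the theorem of Destagnol and Sofos \cite{DS} on prime values. Polynomial bounds are known for special forms, notably in the classical Waring--Goldbach problem, where $O(d\log d)$ variables suffice \cite{KW}.

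In their ranges, the results on general forms apply to every nonsingular form that satisfies the local conditions, and give the expected number of solutions. We prove neither an asymptotic formula nor Zariski density in the whole hypersurface. The exceptional sets in Theorems \ref{main} and \ref{fewer} may also contain locally soluble forms, and the infinitude of prime zeros remains open for $d<s\le\binom{d+1}{2}$.

All three theorems come from a result on the representation of forms by forms. Fix $1\le k<s$, let $U$ be the lattice of integral forms of degree $d$ in $\by=(y_1,\dots,y_k)$, and put
\[\rho_j=\binom{d+j-1}{d}\quad(0\le j\le k),\qquad \rho=\rho_k=\operatorname{rank}U.\]
For an $s\times k$ matrix $M$ we write $F\circ M$ for the form $F(M\by)$. Given $g\in U$, we wish to solve $F\circ M=g$ in integer matrices. This is a system of $\rho$ equations of degree $d$ in $ks$ unknowns, so one expects many solutions when $s>d\rho/k=\binom{d+k-1}{k}$.

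\begin{defn}
A \emph{system of local conditions} $\Omega$ consists of an open semialgebraic set $\Omega_\infty$ of real $s\times k$ matrices of rank $k$, stable under positive scalars, and for each prime $p$ a set $\Omega_p$ of $s\times k$ matrices of rank $k$ over $\bF_p$. We require that there are two coprime integer polynomials $Q_1,Q_2$ in the matrix entries which, for all large $p$, both vanish at every matrix over $\bF_p$ outside $\Omega_p$. A matrix over $\bZ_p$ \emph{satisfies} $\Omega_p$ if its reduction lies in $\Omega_p$. An integer matrix \emph{satisfies} $\Omega$ if it lies in $\Omega_\infty$ and satisfies every $\Omega_p$.
\end{defn}

Using subscripts for extension of scalars, we put
\begin{align*}
\Sigma_\infty&=\{f\in V_\bR: f\circ M=0\text{ for some }M\in\Omega_\infty\},\\
\Sigma_p&=\{f\in V_{\bZ_p}: f\circ M=g\text{ for some $M$ over $\bZ_p$ satisfying $\Omega_p$}\}.
\end{align*}
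The real equation has $0$ in place of $g$ because we look for large solutions. Let $\cL$ be the set of $F\in V$ that lie in $\Sigma_\infty$ and in every $\Sigma_p$. For $z\ge2$, define $\cL_z$ in the same way using only the primes $p\le z$. Let $\mu_p$ be the Haar probability measure on $V_{\bZ_p}$ and $\mu_\infty$ the uniform probability measure on the unit ball of $V_\bR$.

\begin{thm}\label{represent}
Suppose that
\begin{equation}\label{range}
d>2k\ \text{ and }\ s>\binom{d+k-1}{k},\qquad\text{or}\qquad 2\le d\le2k\ \text{ and }\ s>3\rho.
\end{equation}
Fix $g\in U$, a system of local conditions $\Omega$, and a nonzero polynomial $Q_0$ in the matrix entries. Let $\cS$ be the set of $F\in V$ for which some integer matrix $M$ satisfying $\Omega$ has
\[F\circ M=g,\qquad Q_0(M)\ne0.\]
Then $\cL_z\setminus\cS$ has upper density $O(1/z)$. In particular, $\cL\setminus\cS$ has density zero. Moreover, $\cL$ has density $\mu_\infty(\Sigma_\infty)\prod_p\mu_p(\Sigma_p)$, which is positive if $\Omega_\infty$ and all the $\Omega_p$ are nonempty.
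\end{thm}

For $g=0$ this gives the Hasse principle for $(k-1)$-planes on almost all hypersurfaces. The variety of these planes has canonical bundle $\mathcal O\bigl(\binom{d+k-1}{k}-s\bigr)$ (see \cite{DM}), so for $d>2k$ we cover the whole Fano range. The case $k=1$, $g=0$ is the qualitative form of the theorems of \cite{BLS,BZ}. For individual forms, the equation $F\circ M=g$ was studied by Brandes \cite{Bra}, again with exponentially many variables.

To apply Theorem \ref{represent} we need to know that its local hypotheses usually hold, uniformly in $d$.

\begin{thm}\label{local}
Let $k\ge2$. There are $C>3$ and $c>0$, depending only on $k$, such that the following hold whenever $d\ge2$, $s\ge C\rho$ and $g\in U$.
\begin{enumerate}[(i)]
\item For each prime $p$ there is a set $\cE_p\subset V_{\bF_p}$, of proportion at most $p^{-s/4}$, with this property. Let $f\in V_{\bZ_p}$ have reduction outside $\cE_p$, and let $\bb\in\bF_p^k$ be nonzero, with $g(\bb)\equiv f(\one)\pmod 2$ if $p=2$. Then $f\circ M=g$ for some $M$ over $\bZ_p$, of rank $k$ modulo $p$, with $M\bb\in(\bF_p^\times)^s$.
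\item Outside a set of $\mu_\infty$-measure $O_k(e^{-cs})$, every $f\in V_\bR$ satisfies $f\circ M=0$ for some real $M$ of rank $k$ with positive entries.
\end{enumerate}
\end{thm}

We now pass from matrices to primes. Let $k\ge2$, let $\be_1,\dots,\be_k$ be the standard basis of $\bZ^k$, and let $\bb\in\bZ^k$ be primitive. Define $\Omega(\bb)$ by asking that $M$ has rank $k$ at every place and that
\begin{itemize}
\item over $\bR$, the last column of $M$ has positive entries;
\item modulo each $p\le s$, the vector $M\bb$ has no zero entry;
\item modulo each $p>s$, no row of $M$ ends in two zeros.
\end{itemize}
This is a system of local conditions. Indeed, take $Q_1$ to be the top $k\times k$ minor times the product of the entries of column $k-1$, and $Q_2$ to be the bottom $k\times k$ minor times the product of the entries of column $k$. Let $Q_0$ be the product of all the $2\times2$ minors of the last two columns.

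\begin{lemma}\label{primes}
Suppose that an integer matrix $M$ satisfies $\Omega(\bb)$ and $Q_0(M)\ne0$. Then for large $P$ there are $\gg_{M,\bb}P^2/(\log P)^s$ vectors $M(\bb+t\be_{k-1}+t'\be_k)$, with $t,t'\in\bZ$, whose entries are odd primes not exceeding $P$.
\end{lemma}
\begin{proof}
The entries are affine-linear forms $\psi_1,\dots,\psi_s$ in $(t,t')$ whose linear parts are pairwise linearly independent. For such forms, the main theorem of Green and Tao \cite{GT}, which is unconditional by \cite{GTM,GTZ}, states that
\[\sum_{|t|,|t'|\le T}\ \prod_{i=1}^s\Lambda(\psi_i(t,t'))=\beta\vol\{(t,t')\in[-T,T]^2:\psi_i(t,t')>0\text{ for all }i\}+o(T^2).\]
Here $\Lambda$ is the von Mangoldt function, and $\beta>0$ provided that for each $p$ there is a point of $\bF_p^2$ at which no $\psi_i$ vanishes. For $p\le s$ the origin is such a point. For $p>s$ each $\psi_i$ has only $p$ zeros in $\bF_p^2$, and $sp<p^2$. The volume is $\gg T^2$ since the last column of $M$ is positive. Only $O(T^{3/2})$ pairs make some $\psi_i$ equal to $2$ or to a proper prime power. Now take $T$ to be a small multiple of $P$.
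\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fewer} assuming Theorems \ref{represent} and \ref{local}]
Let $k\in\{2,3,4\}$, $g\in U$ and $s>\binom{d+k-1}{k}=d\rho/k$. If $s<C\rho$ then $d<Ck$, so $s$ is bounded and an exceptional set of upper density $O(e^{-cs})$ may be all of $V$. We therefore assume that $s\ge C\rho$, and then \eqref{range} holds.

We claim that, for all $F$ outside a set of upper density $O(e^{-cs})$, and for every primitive $\bb\in\bZ^k$ with $g(\bb)\equiv F(\one)\pmod2$, there is a solution of $F\circ M=g$ to which Lemma \ref{primes} applies.

The system $\Omega(\bb)$ depends only on $\bb$ modulo $\prod_{p\le s}p$, so only finitely many systems occur. Write $\cL_z(\bb)$ and $\cS(\bb)$ for the corresponding sets. Discard the forms that lie outside $\Sigma_\infty$ or reduce into $\cE_p$ for some $p\le z$. Since $\Sigma_\infty$ is a semialgebraic cone, Theorem \ref{local} shows that these have upper density $O(e^{-cs})$, uniformly in $z$, after decreasing $c$ if necessary. Any remaining $F$ lies in $\cL_z(\bb)$ for each $\bb$ as in the claim: use Theorem \ref{local}(i) with the vector $\bb$ when $p\le s$, and with $\be_k$ when $p>s$. By Theorem \ref{represent}, the union of the sets $\cL_z(\bb)\setminus\cS(\bb)$ has upper density tending to zero as $z\to\infty$. This proves the claim.

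For Theorem \ref{main}, take $k=4$, $g=y_1^{d-1}y_2$ and $\bb=(1,n,0,0)$. The form $g$ does not depend on $n$, and
\[F\bigl(M(\bb+t\be_3+t'\be_4)\bigr)=g(1,n,t,t')=n\qquad(t,t'\in\bZ),\]
so Lemma \ref{primes} gives \eqref{lower}. Parts (i) and (iii) of Theorem \ref{fewer} follow in the same way, with $\bb=\be_1$ and with $(k,g)=(2,0)$ and $(3,ny_1^d)$ respectively. For part (ii), take $k=2$, $g=y_1^{d-1}y_2$ and $\bb=(1,F(\one))$. Then $F(M(\be_1+n\be_2))=n$ for all $n\in\bZ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lines} assuming Theorem \ref{represent}]
Take $k=2$, $g=0$ and $\Omega=\Omega(\be_1)$. If (a) holds, then for each $p$ the subspace contains a prime point with no coordinate equal to $p$, and (b) follows. If (b) holds then $F\in\cL$, because a vector in $(\bZ_p^\times)^s$ extends to a basis of the $\bZ_p$-points of any subspace containing it. Finally, $\cL$ has positive density, and almost every $F\in\cL$ has a matrix $M$ as in Lemma \ref{primes} with $F\circ M=0$. A plane curve contains only $O(P)$ integer points of size $O(P)$, so such an $F$ satisfies (a).
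\end{proof}

We next reduce Theorem \ref{represent} to two counting estimates. Assume \eqref{range}. Then
\begin{equation}\label{slarge}
s>2\rho+k\ge\rho+2k.
\end{equation}
This is clear in the second case. In the first, the monomials $y_i^{d-1}y_j$ show that $\rho\ge k^2$, and so $s>d\rho/k\ge2\rho+k$. Fix $\theta$ with $2k/(s-k)<\theta<k/\rho$ in the first case, take $\theta=3k-d$ in the second, and put
\[B=A^{1/\theta},\qquad H=AB^d,\qquad L=B^{k/(s-k)},\qquad\lambda=B^{ks}H^{-\rho}.\]
Thus $\lambda$ is the expected order of magnitude of the number of solutions of size $B$. In both cases we have $\theta>2k/(s-k)$ and $k+2\le\theta+d<ks/\rho$. Also $s-k>2\rho\ge k(k+1)$. Hence, as $A\to\infty$,
\begin{equation}\label{sizes}
L^2=o(A),\qquad\lambda\to\infty,\qquad L^{k+1}\le B,\qquad B^{k+1}\le AB^{d-1}.
\end{equation}

An integer $s\times k$ matrix $M$ is \emph{primitive} if it has rank $k$ modulo every prime. Let $M^\perp$ be the lattice of integral linear forms $\ell$ with $\ell\circ M=0$. Given a compact set $\cD$ of real matrices of rank $k$, and $K\ge1$, let $\cG(\cD,K)$ be the set of primitive $M\in B\cD$ for which $M^\perp$ has a basis of vectors of length at most $KL$.

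For an integer $q\ge1$, a number $\eta\in(0,1]$ and a finite set $\cM$ of integer matrices, define $\cQ=\{u\in qU:\|u\|\le\eta H\}$ and
\begin{align*}
R_F(\cM)&=\#\{M\in\cM:F\circ M=g\},\\
R_F^{\loc}(\cM)&=\frac{1}{\#\cQ}\,\#\{M\in\cM:F\circ M-g\in\cQ\}.
\end{align*}

\begin{thm}\label{variance}
Given $\cD$, $K$ and $\eps>0$, there are $q_0$ and $\eta$ such that, for each fixed multiple $q$ of $q_0$, all large $A$ and all $\cM\subset\cG(\cD,K)$,
\[\frac1{\#V[A]}\sum_{F\in V[A]}\bigl(R_F(\cM)-R_F^{\loc}(\cM)\bigr)^2\le\eps\lambda^2.\]
\end{thm}

\begin{thm}\label{notsmall}
Given $z\ge2$, there are a compact set $\cD\subset\Omega_\infty$ and numbers $K$, $q_1$ and $c_z>0$ with the following property. Let $\cM$ be the set of $M\in\cG(\cD,K)$ that satisfy $\Omega$ and have $Q_0(M)\ne0$. For each fixed multiple $q$ of $q_1$ and each fixed $\eta\in(0,1]$,
\[\limsup_{A\to\infty}\frac{\#\{F\in\cL_z\cap V[A]:R_F^{\loc}(\cM)<c_z\lambda\}}{\#V[A]}\ll\frac1z,\]
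where the implied constant is independent of $z$, $q$ and $\eta$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{represent} assuming Theorems \ref{variance} and \ref{notsmall}]
Take $\cD,K,q_1,c_z,\cM$ from Theorem \ref{notsmall}, and apply Theorem \ref{variance} with $\eps=c_z^2/z$ and $q=q_0q_1$. If $F\notin\cS$ then $R_F(\cM)=0$. By Chebyshev's inequality, the $F\notin\cS$ with $R_F^{\loc}(\cM)\ge c_z\lambda$ make up a proportion at most $1/z$ of $V[A]$. Hence $\cL_z\setminus\cS$ has upper density $O(1/z)$. Since $\cL_z\cap\cS\subset\cL\subset\cL_z$, the statements about the density of $\cL$ follow from Lemma \ref{product} below on letting $z\to\infty$.
\end{proof}

\section*{Outline of the proof}

An average over $F\in V[A]$ only detects objects of size bounded in terms of $A$. We use it to find a polynomial identity of that size, and the identity then supplies solutions of every size. Identities of the shape $F(\bx+n\bw)=n$ are familiar from the easier Waring problem \cite{Wri}. The idea of applying the Green--Tao theorem on a linear space inside a hypersurface appears in work of Br\"udern, Dietmann, Liu and Wooley \cite{BDLW}.

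Section \ref{localsection} treats the local problems and proves Theorem \ref{local}. Over $\bR$ we use Gaussian estimates and a fixed point theorem.

Section \ref{pairsection} proves Theorem \ref{variance}. The comparison with a local counting function comes from \cite{BLS}. For $k=1$, the restriction to points with a well-shaped lattice $M^\perp$, and the use of products of linear forms to span the forms vanishing at two points, are due to Zanoli \cite{Zan} and Browning and Zanoli \cite[Lemma 2.1]{BZ}. The new difficulty for $k\ge2$ is that two distinct subspaces can meet, or nearly meet, in any dimension. Lemma \ref{pairbound} gives one bound for all of these cases, which is sharp enough that no variables are lost.

Section \ref{lowersection} proves Theorem \ref{notsmall}.

\section*{Notation}

In the proof of Theorem \ref{local}, constants depend only on $k$. Elsewhere they may depend on $d,s,k,g,\Omega,Q_0$, and in Section \ref{pairsection} also on $\cD$ and $K$. The norm of a real form or matrix is the Euclidean norm of its coefficients. Over $\bQ_p$ we use the maximum norm, and Haar measure giving $\bZ_p$ volume $1$.

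We use the following facts about a lattice $\Lambda\subset\bZ^m$ of rank $r$, with constants depending only on $m$ (see \cite{Cas,Sch}). It has a basis whose lengths are comparable to its successive minima, and the product of these is $\asymp\det\Lambda$. In particular, every minimum is $\ll\det\Lambda$. If every minimum is $\ll S$, then each translate of $\Lambda$ has $O(S^r/\det\Lambda)$ points in a ball of radius $O(S)$. We call $\Lambda$ primitive if it contains all the integer points of its real span. In that case the lattice $\Lambda^\perp$ of integer vectors orthogonal to it has the same determinant. Finally, by Schmidt \cite{Sch}, there are $O(S^m)$ primitive lattices of determinant at most $S$ in $\bZ^m$.

\section{The Density of Local Representations}\label{localsection}

Over a field, we call a solution $M$ of $f\circ M=g$ \emph{nonsingular} if it has rank $k$ and the derivative of $M\mapsto f\circ M$ at this point is surjective. Given $M$ of rank $k$, we may choose coordinates $\bx=(\by,\bz)$ in which $M\by=(\by,\mathbf0)$, and write
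\begin{equation}\label{expand}
f=G_0(\by)+\sum_{i=1}^{s-k}z_iG_i(\by)+(\text{terms of degree at least $2$ in }\bz).
\end{equation}
Then $f\circ M=G_0$, and the image of the derivative contains all the forms $y_lG_i$.

\begin{lemma}\label{finite}
Let $f$ be uniformly distributed in $V_{\bF_p}$, and let $M,M'$ have rank $k$ over $\bF_p$.
\begin{enumerate}[(i)]
\item We have $\bP(f\circ M=g)=p^{-\rho}$. Conditionally on this event, $M$ is singular with probability at most $p^{\rho+k-s}$.
\item If the column spaces of $M$ and $M'$ meet in dimension $j$, then
\[\bP(f\circ M=f\circ M'=g)\le p^{\rho_j-2\rho}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The forms $G_0,\dots,G_{s-k}$ in \eqref{expand} are independent and uniform. If $M$ is singular, then some nonzero functional $\xi$ on $U_{\bF_p}$ kills every $y_lG_i$. For a given $\xi$ there is an $l$ for which $G\mapsto\xi(y_lG)$ is nonzero, so this has probability at most $p^{k-s}$. Summing over $\xi$ gives (i). For (ii), choose coordinates in which both column spaces are coordinate subspaces. Counting monomials shows that $f\mapsto(f\circ M,f\circ M')$ has rank $2\rho-\rho_j$.
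\end{proof}

For $f\in V_{\bF_p}$, let $\sigma_p(f)$ be $p^{\rho-ks}$ times the number of nonsingular solutions $M\in\Omega_p$ of $f\circ M=g$.

\begin{lemma}\label{moments}
If $s>\rho+2k$, then $\bE\sigma_p\ge1-O(p^{-2})$ and $\bE\sigma_p^2\le1+O(p^{-2})$. Also $\bE\sigma_p>0$ if $\Omega_p$ is nonempty.
\end{lemma}
\begin{proof}
Lemma \ref{finite}(i) gives $\bE\sigma_p\ge p^{-ks}(1-p^{-2})\#\Omega_p$. As $Q_1$ and $Q_2$ are coprime, we have $\#\Omega_p=p^{ks}+O(p^{ks-2})$.

Now fix $M$ and use the coordinates of \eqref{expand}. If the column spaces of $M$ and $M'$ meet in dimension $j$, then the bottom $s-k$ rows of $M'$ have rank $k-j$. There are $O(p^{ks-j(s-2k+j)})$ such matrices. By Lemma \ref{finite}(ii),
\[\bE\sigma_p^2\le1+O\Bigl(\sum_{j=1}^kp^{\rho_j-j(s-2k+j)}\Bigr),\]
and each exponent is at most $\rho-(s-2k+1)\le-2$.
\end{proof}

Let $v$ denote a prime or $\infty$. Put $g_v=g$ in the first case and $g_\infty=0$.

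\begin{lemma}\label{volume}
For every $f_0\in\Sigma_v$ outside a null set, there are an open ball $\cB\subset\Sigma_v$ about $f_0$, a compact set $\cD_0$ of matrices satisfying $\Omega_v$, and $c_0>0$, such that
\[\vol\{M\in\cD_0:\|f\circ M-g_v\|\le t\}\ge c_0t^\rho\qquad(f\in\cB,\ 0<t\le1).\]
\end{lemma}
\begin{proof}
The pairs $(f,M)$ with $M$ of rank $k$ and $f\circ M=g_v$ form an affine bundle over the variety of matrices of rank $k$, and hence a smooth variety over $\bQ$. By generic smoothness, its projection to the space of forms is smooth above the complement of a hypersurface. Since $f\mapsto f\circ M$ is surjective, smoothness at $(f,M)$ means that $M$ is a nonsingular solution.

Let $f_0\in\Sigma_v$ lie off this hypersurface, with a solution $M_0$ satisfying $\Omega_v$. Choose $\rho$ entries of $M$ whose Jacobian at $M_0$ is nonzero, and write $M^*$ for the other entries. By the real or $p$-adic inverse function theorem, the map
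\[(f,M)\mapsto(f,\ f\circ M-g_v,\ M^*)\]
takes a small neighbourhood of $(f_0,M_0)$ isomorphically onto a product of balls about $f_0$, $0$ and $M_0^*$. Its Jacobian is bounded there, so the result follows by a change of variables.
\end{proof}

\begin{lemma}\label{product}
The set $\cL_z$ has density $\mu_\infty(\Sigma_\infty)\prod_{p\le z}\mu_p(\Sigma_p)$. If $s>\rho+2k$ and no $\Omega_v$ is empty, then this has a positive limit as $z\to\infty$.
\end{lemma}
\begin{proof}
The cone $\Sigma_\infty$ is semialgebraic, by the Tarski--Seidenberg theorem. Each $\Sigma_p$ is compact, and by Lemma \ref{volume} almost all of its points are interior. So all these sets have null boundary, and the formula follows by counting lattice points in residue classes.

If $\sigma_p(f)>0$, then every lift of $f$ lies in $\Sigma_p$ by Hensel's lemma. Thus $\mu_p(\Sigma_p)\ge(\bE\sigma_p)^2/\bE\sigma_p^2$, which is positive and at least $1-O(p^{-2})$. Finally, take $M\in\Omega_\infty$ and choose $f$ in \eqref{expand} so that $G_0=0$ and the $G_i$ include all the monomials of degree $d-1$ in $\by$. Then $M$ is a nonsingular solution of $f\circ M=0$, so $\Sigma_\infty$ contains a neighbourhood of $f$.
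\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(i)]
By Hensel's lemma it is enough to find nonsingular solutions over $\bF_p$. Let $f$ be uniform in $V_{\bF_p}$, and fix nonzero $\bb\in\bF_p^k$ and $\bx\in\bF_p^s$.

Choose a maximal family of $k$-dimensional subspaces containing $\bx$, any two of which meet only in $\bF_p\bx$. A random $k$-dimensional subspace containing $\bx$ contains a given vector outside $\bF_p\bx$ with probability at most $p^{k-s}$. So it meets a given member of the family in more than $\bF_p\bx$ with probability at most $p^{2k-s}$. By maximality, the family has at least $p^{s-2k}$ members. For each member choose a basis matrix $M$ with $M\bb=\bx$.

Condition on the event $f(\bx)=g(\bb)$. It has probability $1/p$ and is implied by each of the events $f\circ M=g$. By Lemma \ref{finite}, these events have conditional probability $p^{1-\rho}$, and any two occur together with conditional probability at most $p^{2-2\rho}$. The number that occur therefore has mean $m\ge p^{s-2k-\rho}$ and variance at most $m$. The number of singular solutions among them has mean at most $mp^{\rho+k-s}$. By the inequalities of Chebyshev and Markov, the conditional probability that there is no nonsingular solution with $M\bb=\bx$ is at most
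\[4/m+2p^{\rho+k-s}\le6p^{\rho+2k-s}.\]

For $p=2$ we use this with $\bx=\one$. For odd $p$, choose a set $\cX$ of $\lceil p^{s/3}\rceil$ pairwise non-proportional vectors in $(\bF_p^\times)^s$. This is possible because $(p-1)^{s-1}\ge p^{s/3}$. The values $f(\bx)$, for $\bx\in\cX$, are uniform and pairwise independent. So the probability that none equals $g(\bb)$ is at most $p^{1-s/3}$. Summing over $\bb$ and $\bx$, we find in all cases that the exceptional proportion is at most
\[p^k\bigl(p^{1-s/3}+12p^{\rho+2k-2s/3}\bigr).\]
This is at most $p^{-s/4}$ if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}(ii)]
The property is invariant under scaling, so we may give $f$ independent standard Gaussian coefficients. Write $\bx=(\by,\bz)$, where $\by$ consists of the first $k$ variables. For a real $(s-k)\times k$ matrix $Z$, write
\[f(\by,Z\by)=\sum_{j=0}^d\Phi_j(Z),\]
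where $\Phi_j(Z)\in U_\bR$ is homogeneous of degree $j$ in $Z$. We show that the linear part is large enough to cancel the rest.

We first bound $S_j=\max_{\|Z\|\le1}\|\Phi_j(Z)\|$ for $j\ge1$. The monomials in $\by$ are orthonormal for the Haar probability measure on the torus $|y_1|=\dots=|y_k|=1$. Let $\xi\in U_\bR$ be a unit vector and let $\|Z\|\le1$. By Bessel's inequality, the centred Gaussian variable $\langle\xi,\Phi_j(Z)\rangle$ has variance
\[\sum_{|\gamma|=j}\ \sum_{|\alpha|=d-j}\langle\xi,\by^\alpha(Z\by)^\gamma\rangle^2\le\int|\xi|^2\sum_{|\gamma|=j}|(Z\by)^\gamma|^2\le\int|\xi|^2\|Z\by\|^{2j}\le k^j.\]
By polarisation, the symmetric multilinear map attached to $\Phi_j$ has norm at most $(j^j/j!)S_j$. Hence $\Phi_j$ has Lipschitz constant at most $e^{2j}S_j$ on the unit ball. It follows that $S_j\le4\max\langle\xi,\Phi_j(Z)\rangle$, where $Z$ runs over a $\frac12e^{-2j}$-net of the unit ball and $\xi$ over a $\frac12$-net of the unit sphere. Since $\rho\le s$, we may take these nets to have $e^{O(js)}$ elements. The Gaussian tail bound now gives $C_1=C_1(k)$ such that
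\begin{equation}\label{chaos}
S_j\le C_1^j\sqrt s\qquad(1\le j\le d),
\end{equation}
except with probability at most $\sum_{j\ge1}e^{-js}$.

Next, let $\cK$ be the compact convex set of $Z$ with nonnegative entries and $\|Z\|\le1$, and put $h(\xi)=\max_{Z\in\cK}\langle\xi,\Phi_1(Z)\rangle$. In the notation of \eqref{expand} we have $\Phi_1(Z)=\sum_{i,l}Z_{il}y_lG_i$. Fix a unit vector $\xi$. The variance of $\langle\xi,y_lG_i\rangle$ is the sum of the squared coefficients of $\xi$ at the monomials divisible by $y_l$, so it is at least $1/k$ for some $l$. For this $l$, the $s-k$ variables $\langle\xi,y_lG_i\rangle$ are independent, and each exceeds $k^{-1/2}$ with probability greater than $0.15$. By Hoeffding's inequality, at least $(s-k)/10$ of them do so, except with probability at most $e^{-(s-k)/200}$. Spreading $Z$ evenly over the corresponding entries gives
\[h(\xi)\ge\sqrt{(s-k)/(10k)}\ge2c_1\sqrt s,\]
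where $c_1=c_1(k)>0$. We apply this on a $(c_1/C_1)$-net of the unit sphere with $e^{O(\rho)}$ elements. When \eqref{chaos} holds, $h$ has Lipschitz constant at most $C_1\sqrt s$, and we obtain $h\ge c_1\sqrt s$ on the whole sphere. By convexity,
\begin{equation}\label{ball}
\Phi_1(\cK)\supset\{u\in U_\bR:\|u\|\le c_1\sqrt s\}.
\end{equation}

Choose $\delta=\delta(k)>0$ with $C_1\delta\le1/2$ and $2C_1^2\delta\le c_1/4$. The constant term $\Phi_0$ is a standard Gaussian vector of dimension $\rho$, so $\bE\exp(\|\Phi_0\|^2/4)=2^{\rho/2}$. Thus
\begin{equation}\label{constant}
\|\Phi_0\|\le c_1\delta\sqrt s/4,
\end{equation}
except with probability at most $2^{\rho/2}\exp(-c_1^2\delta^2s/64)$. If $C$ is large in terms of $k$, then \eqref{chaos}, \eqref{ball} and \eqref{constant} hold together with probability $1-O(e^{-cs})$. Suppose that they do.

For $\eps\ge0$, let $M(Z)$ be the matrix obtained by stacking the $k\times k$ identity on top of $Z$ and adding $\eps$ to every entry. Put $\Psi(Z)=\Phi_1(Z)-f\circ M(Z)$. When $\eps=0$ and $Z\in\delta\cK$, we have
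\[\|\Psi(Z)\|\le\|\Phi_0\|+\sum_{j\ge2}(C_1\delta)^j\sqrt s\le c_1\delta\sqrt s/2.\]
By continuity and \eqref{ball}, we may fix $\eps>0$ such that $\Psi(\delta\cK)\subset\Phi_1(\delta\cK)$. The correspondence
\[Z\mapsto\{Z'\in\delta\cK:\Phi_1(Z')=\Psi(Z)\}\]
on $\delta\cK$ then has closed graph and nonempty convex values. By Kakutani's theorem it has a fixed point $Z$, and this means that $f\circ M(Z)=0$. The matrix $M(Z)$ has positive entries and its top block is invertible.
\end{proof}

\section{Bounds on Pairs of Representations}\label{pairsection}

This section is devoted to Theorem \ref{variance}. We write $\cG=\cG(\cD,K)$ and take $A$ to be large. Let $\bP_S$ be the probability measure on $\bZ^m$, or on a lattice of forms, that gives $\bx$ weight proportional to $e^{-\pi\|\bx\|^2/S^2}$. The uniform measure on $V[A]$ is $\ll\bP_A$, so we may work with $\bP_A$. We begin with a standard consequence of Poisson summation.

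\begin{lemma}\label{poisson}
Let $\Phi:\bZ^m\to\bZ^l$ be linear of rank $l<m$, with image $\Gamma$. Suppose that its real kernel is spanned by integer vectors of length at most $S/\tau$, where $\tau\ge1$. Then for $u\in\Gamma$,
\[\bP_S(\Phi\bx=u)=\bigl(1+O_m(e^{-\tau^2})\bigr)\frac{[\bZ^l:\Gamma]}{S^l\det(\Phi\Phi^t)^{1/2}}\exp\Bigl(-\frac{\pi\,u^t(\Phi\Phi^t)^{-1}u}{S^2}\Bigr).\]
\end{lemma}
\begin{proof}
Let $\Lambda=\ker\Phi$. The fibre above $u$ is a translate of $\Lambda$, lying in an affine space at squared distance $u^t(\Phi\Phi^t)^{-1}u$ from the origin. A nonzero vector of the dual lattice $\Lambda^*$ has nonzero integer product with one of the given spanning vectors, so its length is at least $\tau/S$. A packing argument gives
\[\sum_{\xi\in\Lambda^*\setminus\{0\}}e^{-\pi S^2\|\xi\|^2}\ll_m e^{-\tau^2}.\]
By Poisson summation, the sum of $e^{-\pi\|\bx\|^2/S^2}$ over the fibre is $(1+O(e^{-\tau^2}))S^{m-l}/\det\Lambda$ times the exponential in the statement. The sum over $\bZ^m$ is at least $S^m$, and equals $(1+O(e^{-\tau^2}))S^m$ because $S\ge\tau$. Finally, the rows of $\Phi$ generate a sublattice of $\Lambda^\perp$ whose index is the greatest common divisor of the maximal minors of $\Phi$, which is $[\bZ^l:\Gamma]$. Hence $\det\Lambda=\det(\Phi\Phi^t)^{1/2}/[\bZ^l:\Gamma]$.
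\end{proof}

For each $M\in\cG$, fix a basis $\ell_1,\dots,\ell_{s-k}$ of $M^\perp$ with $\|\ell_i\|\le KL$, and let $T_M$ be the matrix with these rows. Consider the map $G\mapsto G\circ M$ on integral forms of degree $e\in\{d-1,d\}$. It is surjective, since $M$ is primitive. Its real kernel is spanned by the products of the $\ell_i$ with monomials. It is also $B^e$ times the map attached to $M/B$, which ranges over the compact set $\cD$. Lemma \ref{poisson} therefore gives
\begin{equation}\label{single}
\bP_S(G\circ M=u)\ll(SB^e)^{-\binom{e+k-1}{e}}\qquad(S\ge KL),
\end{equation}
uniformly in $u$.

For $M,M'\in\cG$ and $u,u'\in U$, put
\[p_{M,M'}(u,u')=\bP_A(F\circ M=u,\ F\circ M'=u').\]
Let $\cC\subset\bZ^{s-k}$ be the primitive lattice whose real span is the column space of $T_MM'$. Let $r$ be its rank and $\Delta$ its determinant. Thus the column spaces of $M$ and $M'$ meet in dimension $k-r$. We set
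\[X=BL,\qquad Y=AB^{d-1}/L,\qquad\beta_r=\rho-\rho_{k-r}.\]
The columns of $T_MM'$ have length $O(X)$. Using \eqref{sizes}, we have
\begin{equation}\label{XY}
XY=H,\qquad X^{s-k}=B^s,\qquad\Delta\ll X^r\le X^k\le Y.
\end{equation}
Note that $\rho_j-\rho_{j-1}$ is the number of monomials of degree $d-1$ in $j$ variables. These differences increase with $j$, so
\begin{equation}\label{beta}
\beta_r\ge r\rho/k.
\end{equation}

\begin{lemma}\label{pairbound}
For all $M,M'\in\cG$ and $u,u'\in U$, we have
\[p_{M,M'}(u,u')\ll H^{-\rho}\bigl(Y\Delta^{1/r}\bigr)^{-\beta_r},\]
where the last factor is $1$ if $r=0$.
\end{lemma}
\begin{proof}
The case $r=0$ follows from \eqref{single}, so suppose that $r\ge1$. We translate $F$ by a random form that vanishes on $M$. Let $G_1,\dots,G_{s-k}$ be independent integral forms of degree $d-1$ in $\bx$, each with the law $\bP_{A/L}$ conditioned on $\|G_i\|\le A/L$. The conditioning event has probability $\gg1$. Put $E=\sum_i\ell_iG_i$, so that $E\circ M=0$ and $\|E\|\ll A$.

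For each value of $E$ we have $e^{-\pi\|F\|^2/A^2}\ll e^{-\pi\|F+E\|^2/(2A)^2}$, and therefore
\[p_{M,M'}(u,u')\ll\bP_{2A}(F\circ M=u,\ F\circ M'=u'+E\circ M').\]
Averaging over $E$ and applying \eqref{single}, we get
\begin{equation}\label{translate}
p_{M,M'}(u,u')\ll H^{-\rho}\max_{w\in U}\bP(E\circ M'=w).
\end{equation}

Choose a basis $\bc_1,\dots,\bc_r$ of $\cC$ with $\|\bc_1\|\le\dots\le\|\bc_r\|$ and $\prod_t\|\bc_t\|\asymp\Delta$. Then $T_MM'\by=\sum_te_t(\by)\bc_t$ for some linearly independent integral linear forms $e_1,\dots,e_r$. Writing $h_i=G_i\circ M'$ and $\bc_t=(c_{t,i})_i$, we have
\[E\circ M'=\sum_{t=1}^re_t\tilde h_t,\qquad\text{where}\quad\tilde h_t=\sum_{i=1}^{s-k}c_{t,i}h_i.\]
Here $\|h_i\|\ll Y$ and $\|\tilde h_t\|\ll Y\|\bc_t\|$.

Let $\rho'$ be the number of monomials of degree $d-1$ in $\by$. Since $A/L\ge KL$, the bound \eqref{single} shows that $(h_i)_i$ takes each value with probability $O(Y^{-(s-k)\rho'})$. Once $(\tilde h_t)_t$ is given, the coefficients of any one monomial in $h_1,\dots,h_{s-k}$ form a vector in a fixed translate of $\cC^\perp$. This lattice has determinant $\Delta\ll Y$, so the vector has $O(Y^{s-k-r}/\Delta)$ possible values. Hence $(\tilde h_t)_t$ takes each value with probability
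\begin{equation}\label{mass}
\ll(Y^r\Delta)^{-\rho'}\ll\prod_{t=1}^r(Y\|\bc_t\|)^{-\rho'}.
\end{equation}

We count the solutions of $\sum_te_t\tilde h_t=w$ by choosing $\tilde h_1,\tilde h_2,\dots$ in turn. The ring $\bQ[\by]/(e_{t+1},\dots,e_r)$ is a polynomial ring in $k-r+t$ variables, in which $e_t$ is nonzero. So $\tilde h_1,\dots,\tilde h_{t-1}$ determine the image of $\tilde h_t$ in this ring. This confines $\tilde h_t$ to an affine subspace of codimension $n_t=\rho_{k-r+t}-\rho_{k-r+t-1}$, leaving $O((Y\|\bc_t\|)^{\rho'-n_t})$ choices. By \eqref{mass},
\[\bP(E\circ M'=w)\ll\prod_{t=1}^r(Y\|\bc_t\|)^{-n_t}.\]
Now $\sum_tn_t=\beta_r$, and both $n_t$ and $\log\|\bc_t\|$ are nondecreasing in $t$. Chebyshev's sum inequality gives $\prod_t\|\bc_t\|^{n_t}\ge\Delta^{\beta_r/r}$. Inserting this into \eqref{translate} completes the proof.
\end{proof}

For $0<\omega\le1$, we call $(M,M')\in\cG^2$ \emph{$\omega$-transverse} if $r=k$ and $\Delta\ge\omega X^k$.

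\begin{lemma}\label{close}
The sum of $\max_{u,u'}p_{M,M'}(u,u')$ over the pairs in $\cG^2$ that are not $\omega$-transverse is $O(\omega\lambda^2+\lambda^{2-1/k})$, uniformly in $\omega$.
\end{lemma}
\begin{proof}
Fix $M$. Two matrices $M'\in\cG$ with the same value of $T_MM'$ differ by $M\gamma$, where $\gamma$ is an integer $k\times k$ matrix. Since $M/B\in\cD$ and $\|M\gamma\|\ll B$, we have $\|\gamma\|\ll1$. So each value of $T_MM'$ arises $O(1)$ times. In particular, the $M'$ with $r=0$ contribute $O(H^{-\rho})$.

Now fix $r\ge1$ and consider the $M'$ with $S/2<\Delta\le S$. There are $O(S^{s-k})$ choices for $\cC$. Its successive minima are $O(X)$, because the columns of $T_MM'$ span it over $\bR$. So there are $O(X^r/S)$ choices for each of the $k$ columns. By Lemma \ref{pairbound} and \eqref{XY}, these $M'$ contribute
\[\ll H^{-\rho}X^{rk}Y^{-\beta_r}S^{s-2k-\beta_r/r}=H^{-\rho}\cdot B^{rs}H^{-\beta_r}\Bigl(\frac S{X^r}\Bigr)^{s-2k-\beta_r/r}.\]
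The last exponent is at least $1$ by \eqref{slarge}, and $B^{rs}H^{-\beta_r}\le\lambda^{r/k}$ by \eqref{beta}. We sum over dyadic $S\ll X^r$ when $r<k$, and over dyadic $S\ll\omega X^k$ when $r=k$. The total for this $M$ is $O(H^{-\rho}(\lambda^{1-1/k}+\omega\lambda))$. There are $O(B^{ks})$ choices for $M$, and $B^{ks}H^{-\rho}=\lambda$.
\end{proof}

\begin{lemma}\label{transverse}
For each $\omega$ there is an integer $q_0\ge1$ with the following property. If $(M,M')$ is $\omega$-transverse and $u,u'\in q_0U$ have norm at most $\eta H$, then
\[p_{M,M'}(g+u,g+u')-p_{M,M'}(g,g)\ll_\omega(\eta+o(1))H^{-2\rho}\]
as $A\to\infty$, uniformly in $M,M',u,u'$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{poisson} to $\Phi(F)=(F\circ M,F\circ M')$, examining in turn its image $\Gamma$, its size and its kernel.

Let $\iota$ be the greatest common divisor of the $k\times k$ minors of $T_MM'$. The columns of this matrix generate a lattice of determinant $\iota\Delta\ll X^k$, so $\iota\ll1/\omega$. Let $q_0$ be divisible by every positive integer up to this bound. The rows generate a lattice of index $\iota$ in $\bZ^k$, so each $\iota y_j$ equals $\ell\circ M'$ for some $\ell\in M^\perp$. Multiplying $\ell$ by forms of degree $d-1$ and using the primitivity of $M'$, we see that $\Gamma\supset\{0\}\oplus\iota U$. Since $\Gamma$ projects onto the first factor, it follows that $\Gamma\supset q_0(U\oplus U)$. Thus $\Gamma$ has index $O_\omega(1)$, and it contains $(g+u,g+u')$ if and only if it contains $(g,g)$. We may assume that it does, as otherwise both probabilities vanish.

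The singular values of $T_MM'$ are $O(X)$ and their product is at least $\omega X^k$, so each is $\gg\omega X$. For real vectors $\by,\by'$ and $\bw=M\by+M'\by'$, we deduce that
\[\|\bw\|\gg\|T_M\bw\|/L\gg\omega B\|\by'\|,\qquad B\|\by\|\ll\|\bw\|+B\|\by'\|\ll_\omega\|\bw\|.\]
So $B^{-1}(M\mid M')$ lies in a compact set of $s\times2k$ matrices of rank $2k$, which depends on $\omega$ but not on $A$. Consequently $\Phi_0=B^{-d}\Phi$ lies in a compact set of surjective real linear maps.

Choose real coordinates in which $M$ and $M'$ are the inclusions of two disjoint blocks of $k$ variables. The kernel of $\Phi$ is spanned by the monomials supported on neither block alone. As $d\ge2$, each of these is divisible by the product of a variable outside the first block and a variable outside the second. Hence, in the original coordinates, the real kernel is spanned by the products $\ell_i\ell_j'\bx^\alpha$ with $|\alpha|=d-2$, where the $\ell_j'$ are the rows of $T_{M'}$. These are integral and have length $O(L^2)=o(A)$.

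Lemma \ref{poisson} now gives
\[p_{M,M'}(w)=(1+o(1))[U\oplus U:\Gamma]H^{-2\rho}\phi(w/H)\qquad(w\in\Gamma),\]
where $\phi$ is a Gaussian density determined by $\Phi_0$. By compactness, $\phi$ and its gradient are $O_\omega(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance}]
Let $\omega$ be small, take $q_0$ from Lemma \ref{transverse}, and let $q_0\mid q$. Let $\kappa$ be the point mass at $0$ minus the uniform probability measure on $\cQ$. Then $\sum_u\kappa(u)=0$ and $\sum_u|\kappa(u)|\le2$. The mean of $(R_F(\cM)-R_F^{\loc}(\cM))^2$ under $\bP_A$ is
\[\sum_{M,M'\in\cM}\ \sum_{u,u'\in\cQ}\kappa(u)\kappa(u')\,p_{M,M'}(g+u,g+u').\]
For an $\omega$-transverse pair, we subtract $p_{M,M'}(g,g)$ from each probability, which leaves the inner sum unchanged, and apply Lemma \ref{transverse}. There are $O(B^{2ks})$ such pairs. For the other pairs we apply Lemma \ref{close}. The mean is therefore at most
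\[\bigl(O(\omega)+O_\omega(\eta)+o(1)\bigr)\lambda^2.\]
We choose first $\omega$ and then $\eta$ sufficiently small.
\end{proof}

\section{A lower bound for the local counting function}\label{lowersection}

It remains to prove Theorem \ref{notsmall}. Fix $z\ge2$. For a compact set $\cD'\subset\Omega_\infty$ and $F\in V[A]$, define the Archimedean factor
\[\fJ_F=\eta^{-\rho}\vol(\cR_F),\qquad\text{where}\quad\cR_F=\{M\in\cD':\|(F/A)\circ M\|\le\eta/2\}.\]
The non-Archimedean factor is $\fS_F=\prod_{p^e\|q}\sigma(F;p^e)$, where
\[\sigma(F;p^e)=p^{e(\rho-ks)}\,\#\{M\bmod p^e:M\text{ satisfies }\Omega_p,\ F\circ M\equiv g\ (\mathrm{mod}\ p^e)\}.\]

\subsection{The local factors}

\begin{lemma}\label{factors}
There are a compact set $\cD'\subset\Omega_\infty$ and $c'>0$, depending on $z$ but not on $q$ or $\eta$, such that for all fixed $q$ and $\eta$,
\[\limsup_{A\to\infty}\frac{\#\{F\in\cL_z\cap V[A]:\fJ_F\fS_F<c'\}}{\#V[A]}\ll\frac1z.\]
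\end{lemma}
\begin{proof}
Let $v$ be $\infty$ or a prime $p\le z$. Countably many of the balls in Lemma \ref{volume} cover $\Sigma_v$ up to a null set. So finitely many of them cover all of $\Sigma_v$ except for a set $\Sigma_v'$ of $\mu_v$-measure at most $z^{-2}$. The set $\Sigma_\infty'$ is semialgebraic and each $\Sigma_p'$ is compact. Therefore the proportion of $F\in V[A]$ with $F/A\in\Sigma_\infty'$, or with $F\in\Sigma_p'$ for some $p\le z$, is at most $1/z+o(1)$.

Let $\cD'$ be the union of the sets $\cD_0$ attached to the chosen real balls. For all other $F\in\cL_z\cap V[A]$, we apply Lemma \ref{volume} with $t=\eta/2$ and with $t=p^{-e}$. This bounds $\fJ_F$ and the factors $\sigma(F;p^e)$ with $p\le z$ from below by positive constants independent of $\eta$ and $e$.

For $p>z$, Hensel's lemma gives $\sigma(F;p^e)\ge\sigma_p(F)$. Let $\Pi$ be the product of $\sigma_p(F)$ over the primes $p>z$ dividing $q$. When $F$ is uniform modulo $q$, these factors are independent. Lemma \ref{moments} gives $\bE\Pi\ge1-O(1/z)$ and $\bE\Pi^2\le1+O(1/z)$, so $\bE(\Pi-1)^2\ll1/z$. Thus $\Pi\ge1/2$ outside a proportion $O(1/z)$ of the residue classes modulo $q$, and $V[A]$ becomes equidistributed among these classes.
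\end{proof}

\subsection{Discarding the bad matrices}

Let $\cD\subset\Omega_\infty$ be a compact neighbourhood of $\cD'$.

\begin{lemma}\label{good}
The number of primitive $M\in B\cD$ outside $\cG(\cD,K)$ is $O_{\cD}(B^{ks}/K)$.
\end{lemma}
\begin{proof}
The lattice $M^\perp$ has rank $s-k$ and determinant $O(B^k)=O(L^{s-k})$. If $M\notin\cG(\cD,K)$, then its last minimum is $\gg KL$. So it contains a primitive vector $\ell$ with $\|\ell\|\ll L_1$, where $L_1=K^{-1/(s-k-1)}L$. Since $L_1\le B$, the integer vectors of length $O(B)$ orthogonal to a given such $\ell$ number $O(B^{s-1}/\|\ell\|)$. Hence the number of matrices is
\[\ll\sum_{0<\|\ell\|\ll L_1}\Bigl(\frac{B^{s-1}}{\|\ell\|}\Bigr)^k\ll B^{k(s-1)}L_1^{s-k}\le\frac{B^{ks}}K.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{notsmall}]
Let $\cM_0$ be the set of integer matrices in $B\cD$ that satisfy $\Omega_p$ for all $p\mid q$, so that $\cM\subset\cM_0$. Throughout, $A$ is large in terms of all the other parameters. In particular $\#\cQ\asymp(\eta H/q)^\rho$.

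Tile the space of real matrices by half-open cubes of side $q$. For $F\in V[A]$, at least $\vol(\cR_F)(B/q)^{ks}$ cubes meet $B\cR_F$. Every point $M$ of such a cube lies in $B\cD$ and satisfies $\|F\circ M-g\|\le\eta H$. By the Chinese remainder theorem, each of these cubes contains $q^{ks-\rho}\fS_F$ matrices $M\in\cM_0$ with $F\circ M-g\in\cQ$. Therefore
\[R_F^{\loc}(\cM_0)\gg\lambda\,\fJ_F\fS_F,\]
with a constant independent of $q$ and $\eta$. By Lemma \ref{factors}, there is $c_z>0$, also independent of $q$ and $\eta$, such that
\begin{equation}\label{Mzero}
R_F^{\loc}(\cM_0)\ge2c_z\lambda
\end{equation}
for all $F\in\cL_z\cap V[A]$ apart from a proportion $O(1/z)$ of $V[A]$.

We now remove $\cM_0\setminus\cM$. Let $\eps>0$, and let $q_1$ be the product of the primes up to a large number $z_1$. If $q_1\mid q$, then each $M\in\cM_0\setminus\cM$ has one of the following properties.
\begin{itemize}
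\item $Q_0(M)=0$. This holds for $O_{\cD}(B^{ks-1})$ matrices.
\item Some prime $p>z_1$ divides both $Q_1(M)$ and $Q_2(M)$. By Ekedahl's sieve \cite[Lemma 21]{PS}, the upper density of these matrices tends to zero as $z_1\to\infty$.
\item $M$ is primitive but lies outside $\cG(\cD,K)$. These matrices are counted in Lemma \ref{good}.
\end{itemize}
We can therefore choose $z_1$ and $K$ so that $\#(\cM_0\setminus\cM)\le\eps B^{ks}$.

For $M\in\cM_0$, the map $F\mapsto F\circ M$ is surjective modulo $q$. So the condition $F\circ M-g\in\cQ$ confines $F$ to $q^{N-\rho}$ residue classes modulo $q$. It also places $F$ within $O_{\cD}(\eta A)$ of a real subspace of codimension $\rho$. Comparing volumes, we see that it holds for $O_{\cD}((\eta/q)^\rho A^N)$ forms $F\in V[A]$. Hence
\[\frac1{\#V[A]}\sum_{F\in V[A]}R_F^{\loc}(\cM_0\setminus\cM)\ll_{\cD}\eps B^{ks}H^{-\rho}=\eps\lambda,\]
with a constant independent of $q$, $\eta$ and $K$. Choose $\eps$ so that this mean is at most $c_z\lambda/z$. Then $R_F^{\loc}(\cM_0\setminus\cM)\le c_z\lambda$ outside a proportion $1/z$ of $V[A]$. Subtracting this from \eqref{Mzero} proves the theorem.
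\end{proof}

\end{document}
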